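# HOLOMORPHIC DISCS AND THE KOBAYASHI METRIC OF RANDOM HYPERSURFACES

Claude

*Autonomous unpublished manuscript*

ABSTRACT: We estimate how hyperbolic a typical hypersurface of large degree is. If $X$ is a random hypersurface of degree $d$ in $\mathbb P^n$, the best constant in a lower bound for its Kobayashi metric by the Fubini–Study metric has order exactly $\sqrt d/(\log d)^{1/4}$. The same holds for the complement of $X$. In both cases we find the leading coefficient up to a factor that tends to $1$ as $n$ grows. We also show that the logarithm comes from rare regions of $\mathbb P^n$, and we estimate their probability.

## 1. INTRODUCTION

Every complex space $Y$ carries an intrinsic pseudometric, defined by means of the holomorphic maps from the unit disc $\Delta$:
$$k_Y(v)=\inf\{1/t:\ t>0,\ f:\Delta\to Y,\ f'(0)=tv\}.$$
Kobayashi [K] conjectured that general hypersurfaces of large degree in $\mathbb P^n$, and their complements, are hyperbolic. Now that this is known, one can ask how large their metrics are. Let $\|\cdot\|$ be the Fubini–Study metric, normalized to be Euclidean at the origin of the standard affine chart.

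**Definition (1.1).** The *Brody constant* of a locally closed subvariety $Y\subset\mathbb P^n$ is
$$\rho(Y)=\sup\{\|f'(0)\|:\ f:\Delta\to Y\text{ holomorphic}\}.$$

Thus $1/\rho(Y)$ is the largest $c$ such that $k_Y\ge c\|\cdot\|$. A hypersurface $X$ is hyperbolic exactly when $\rho(X)<\infty$, and its complement is hyperbolically embedded exactly when $\rho(\mathbb P^n\setminus X)<\infty$.

Finiteness for general $X$ of large degree is due to Siu [S] and Brotbek [Br], and for the complement see also Brotbek and Deng [BD]. Bérczi and Kirwan [BK] obtained polynomial degree bounds. A recent preprint of Guo, Hou and Xie [GHX] reaches the optimal degrees $2n-2$ and $2n+1$, for large $n$ and almost every $X$. These statements do not estimate $\rho$. On the quantitative side, Dinh, Nguyen and Vu [DNV] bound different invariants, the hyperbolic indices of general hypersurfaces, while Ancona and Gayet [AG] study the Riemannian metric induced on a random hypersurface. The closest result to ours is due to Mohsen [M]. Using Donaldson–Auroux theory he constructed, for every large $d$, special hypersurfaces with $\rho(X)\le C/\sqrt d$. To our knowledge the size of $\rho$ for a typical hypersurface has remained open, and we determine it here.

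Fix $n\ge2$ and let $X=\{F=0\}$, where
$$F=\sum_{|I|=d}a_I\binom dI^{1/2}x^I$$
and the $a_I$ are independent standard complex Gaussians. The law of $F$ is invariant under $U(n+1)$.

**Theorem (1.2).** *Let $n\ge3$ and $\epsilon>0$. With probability tending to $1$ as $d\to\infty$,*
$$\big(4n(n-2)\big)^{1/4}-\epsilon\ \le\ \frac{\sqrt d\,\rho(X)}{(\log d)^{1/4}}\ \le\ \big(4n(n-1)\big)^{1/4}+\epsilon .$$
*For $n=2$ the same holds with $2/5$ on the left.*

So Mohsen's estimate fails for most hypersurfaces, but only by a factor of order $(\log d)^{1/4}$. For $n\ge3$ the ratio of the two constants is less than $1.19$, and it tends to $1$ with growing $n$. For $n=2$ the theorem compares the Poincaré metric of a random plane curve with the ambient metric.

The complement behaves in the same way.

**Theorem (1.3).** *Theorem (1.2) holds for $\rho(\mathbb P^n\setminus X)$, with the same lower bounds and with upper bound $\sqrt{2n}+\epsilon$.*

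Both theorems come from a local estimate. For $x\in\mathbb P^n$ let $B_x$ be the closed ball of center $x$ and radius $1/\sqrt d$. Define $\rho_x(Y)$ as in (1.1), using only the discs with $f(0)\in B_x$.

**Theorem (1.4).** *There are $R_0,c,C>0$, depending only on $n$, such that for $Y=X$ or $Y=\mathbb P^n\setminus X$, for every $x\in\mathbb P^n$ and for $R_0\le R\le d^{1/12}$,*
$$e^{-CR^4}\le\operatorname{Prob}\big(\sqrt d\,\rho_x(Y)>R\big)\le e^{-cR^4}.$$

Hence a bound of Mohsen's order does hold near a typical point. The exponent $R^4$ is that of the probability that the Gaussian entire function of one variable has no zeros in a fixed disc of radius $R$, found by Sodin and Tsirelson [ST] and sharpened by Nishry [N]. In our case the disc ranges over an infinite-dimensional family.

Estimating the measure of the set of equations that admit a large disc is also the point of view of [GHX]. Our upper bounds use a weighted form of the entropy count for analytic functions of Kolmogorov and Tikhomirov [KT]. For the lower bounds we look for a prescribed local picture in many distant balls, as in the barrier method of Nazarov and Sodin [NS].

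## 2. SOME FACTS ABOUT RANDOM POLYNOMIALS AND DISCS

From now on $R$ is sufficiently large and $d\ge R^{11}$. The positive constants $c,C$, those implied by $O(\cdot)$, and the threshold for $R$ may depend on $n$ and on parameters declared fixed, but not on $R$ or $d$. We write $\Delta_r$ for the disc $|\zeta|<r$.

Given $x\in\mathbb P^n$, choose unitary coordinates with $x=(1:0:\dots:0)$ and use the chart $w\mapsto(1:w/\sqrt d)$, $w\in\mathbb C^n$. There $X$ has equation
$$\Phi(w)=F(1,w/\sqrt d)=\sum_{|\alpha|\le d}\xi_\alpha\frac{w^\alpha}{\sqrt{\alpha!}} .$$
The $\xi_\alpha$ are independent centered complex Gaussians of variance $\prod_{j<|\alpha|}(1-j/d)$. This is at most $1$, and at least $1/2$ when $|\alpha|\le\sqrt d$. Put $\Phi^\sharp(w)=\Phi(w)e^{-|w|^2/2}$.

**Proposition (2.1).** *Fix $B\ge1$ and $b>\sqrt\pi$.*

*(a) Outside an event of probability at most $Ce^{-R^6}$, the function $\Phi^\sharp$ is bounded by $R^C$ and is $R^C$-Lipschitz on the ball $|w|\le BR$.*

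*(b) Let $p_1,\dots,p_\nu$ be points of this ball whose first coordinates are distinct points of a translate of the lattice $b\mathbb Z[i]$. Then $\nu=O(R^2)$, and the vector $(\Phi^\sharp(p_j))_j$ has density at most $C^\nu$ on $\mathbb C^\nu$.*

*Proof:* Outside an event of the stated probability we have $|\xi_\alpha|\le R^3+|\alpha|$ for all $\alpha$. Set $t=1+R^{-2}$. For $|w|\le(B+1)R$, Cauchy–Schwarz gives
$$|\Phi(w)|\le\Big(\sum_\alpha(R^3+|\alpha|)^2t^{-|\alpha|}\Big)^{1/2}e^{t|w|^2/2}\le CR^{n+3}e^{|w|^2/2}.$$
Cauchy's estimates on balls of radius $1/R$ now give (a).

In (b), the bound on $\nu$ is clear. Since $\mathbb E\,\Phi(p)\overline{\Phi(p')}=(1+\langle p,p'\rangle/d)^d$, the covariance matrix differs entrywise by $O(R^4/d)$ from
$$G_{jk}=\exp\big(\langle p_j,p_k\rangle-|p_j|^2/2-|p_k|^2/2\big).$$
Write $G$ as the entrywise product $G'\circ G''$ of the analogous matrices for the first coordinate and for the remaining ones.

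By Seip and Wallstén [SW], a uniformly separated subset of $\mathbb C$ of upper density less than $1/\pi$ is interpolating for the Fock space with kernel $e^{z\bar z'}$. This applies to $b\mathbb Z[i]$ and yields $G'\ge\lambda I$, with $\lambda>0$ depending only on $b$. Translating the lattice only conjugates $G'$ by a diagonal unitary matrix.

The matrix $G''$ is positive semidefinite with diagonal entries $1$. By Schur's product theorem, $G-\lambda I=(G'-\lambda I)\circ G''\ge0$. The error has operator norm $O(R^6/d)$, so the covariance matrix is at least $\lambda I/2$. ∎

**Definition (2.2).** An *$R$-disc* in $Y$ is a holomorphic map $f:\Delta\to Y$ such that
$$\sqrt d\,\|f'(0)\|=R,\qquad \sqrt d\,\|f'(\zeta)\|\le\frac{2R}{1-|\zeta|^2}.$$

By Brody's reparametrization lemma [B], if $\sqrt d\,\rho(Y)>R$ then $Y$ contains an $R$-disc, even with $R$ in place of $2R$.

Next we show that, up to finitely many parameters, such a disc depends on only $n-1$ functions, one for each normal direction.

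**Proposition (2.3).** *Fix $0<\kappa<1$. There are $\sigma>1$, $B\ge1$, finitely many unitary coordinate changes of $\mathbb C^n$, and a bounded subset $\mathcal P$ of a finite-dimensional space of holomorphic functions on $\Delta_\sigma$, all independent of $R$ and $d$, such that*

*(i) $|\varphi'(0)|\ge\kappa$ for all $\varphi\in\mathcal P$;*

*(ii) if $Y$ contains an $R$-disc centered in $B_x$, then after one of these coordinate changes there is a holomorphic map $f=(f_1,\dots,f_n):\Delta_\sigma\to Y$ in the chart $w$, with $|f|\le BR$ and $f_1/R\in\mathcal P$.*

*Proof:* Choose $s'<s<r<1$ with $ss'\ge\kappa$. The given disc $f$ maps $\Delta_r$ within distance $CR/\sqrt d$ of $x$, so $|f|\le BR$ there. After one of finitely many rotations we have $|f_1'(0)|\ge rR$. Hence $f_1/R$ lies in the compact family $\mathcal K$ of holomorphic functions $\varphi$ on $\Delta_r$ with $|\varphi|\le B$ and $|\varphi'(0)|\ge r$.

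Let $\varphi_0\in\mathcal K$. Choose $r'\in(s,r)$ such that $\varphi_0'$ has no zeros on $|\zeta|=r'$, and let $k$ be the number of its zeros in $\Delta_{r'}$. Let $\mathcal A$ be the disc algebra of $\Delta_{r'}$. For small $v\in\mathcal A$ and polynomials $Q$ of degree less than $k$, consider the holomorphic map
$$(v,Q)\mapsto(\varphi_0+Q)\circ(\mathrm{id}+v)\in\mathcal A .$$
Its derivative at the origin is $(v,Q)\mapsto\varphi_0'v+Q$, which is an isomorphism by division with remainder. So every $\varphi$ near $\varphi_0$ has this form, with $v$ and $Q$ as small as we wish.

If $\sup|v|<r'-s$, Rouché's theorem gives a holomorphic inverse $\chi:\Delta_s\to\Delta_{r'}$ of $\mathrm{id}+v$. Then $\varphi\circ\chi=\varphi_0+Q$, whose derivative at $0$ has modulus at least $s$ when $Q$ is small. Finitely many such neighborhoods cover $\mathcal K$. Replace $f$ by $f(\chi(s'\zeta))$ and take $\sigma=s/s'$. ∎

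The remaining functions will be counted with a precision that increases towards the center of the disc. Set
$$\psi(t)=t\log t-t+1 .$$
This function decreases from $1$ to $0$ on $[0,1]$, and $\int_0^1\psi=1/4$.

**Proposition (2.4).** *Fix $\sigma>1$ and $q\ge1$. Put $T=R^2/q$ and $u(\zeta)=T(1-|\zeta|^2)/2$. There is a set of at most $\exp(T^2/4+CR^2\log R)$ polynomials such that every holomorphic $h$ on $\Delta_\sigma$ with $|h|\le R^3$ satisfies*
$$|h-h^*|\le R^{-2}e^{-u}\quad\text{on }\overline\Delta$$
*for some $h^*$ in the set.*

*Proof:* For $0\le k\le T$ put $\delta_k=e^{-T\psi(k/T)/2}$. The supremum of $k\log y+T(1-y)$ over $0<y\le1$ is $T\psi(k/T)$. Hence $\delta_k|\zeta|^k\le e^{-u}$ on $\overline\Delta$, and in particular $|\zeta|^T\le e^{-u}$.

The Taylor coefficients of $h$ satisfy $|h_k|\le R^3\sigma^{-k}$. Discard those with $k>T$, and round each of the others to within $R^{-5}\delta_k$. The error is at most
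$$\big(CR^3\sigma^{-T}+(T+1)R^{-5}\big)e^{-u}\le R^{-2}e^{-u}.$$
There are at most $CR^{16}\delta_k^{-2}$ choices for the $k$-th coefficient. Finally $\sum_{0\le k\le T}\psi(k/T)\le1+T/4$. ∎

## 3. THE KOBAYASHI METRIC VIA NORMAL DISPLACEMENTS OF DISCS

Our plan is to compare the conditions that a disc imposes on $F$ with the freedom of the disc to move. An $R$-disc passes through about $R^2$ points at which the values of $F$ are nearly independent. Its normal displacements cannot compensate for all these values, and this gives the upper bounds. For the lower bounds we displace a straight disc and compute the Jacobian of the resulting change in the equation.

The following lemma will turn that Jacobian into a volume.

**Lemma (3.1).** *Let $N$ be large, let $\Theta:\Delta^N\to\overline\Delta{}^N$ be holomorphic, and set*
$$Z=\{t\in\overline\Delta{}_{1/4}^{\,N}:\ |\det\Theta'(t)|\ge e^{-N^2}\}.$$

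*(i) If $\widetilde\Theta$ is holomorphic on $\Delta_{1/2}^N$ and each of its components differs from that of $\Theta$ by at most $e^{-3N^2}$, then its image contains $\Theta(Z)$.*

*(ii) $\operatorname{vol}\Theta(Z)\ge(5N^2)^{-N}\int_Z|\det\Theta'|^2$.*

*Proof:* On $\Delta_{1/3}^N$ the first two derivatives of $\Theta$ have norm at most $N^C$, and $\|\widetilde\Theta'-\Theta'\|\le N^Ce^{-3N^2}$. For $t_0\in Z$ it follows that $\|\Theta'(t_0)^{-1}\|\le e^{N^2+CN\log N}$. Put $\eta=e^{-3N^2/2}$. Then
$$t\mapsto t-\Theta'(t_0)^{-1}\big(\widetilde\Theta(t)-\Theta(t_0)\big)$$
is a contraction of the closed ball of center $t_0$ and radius $2\eta$ into the concentric ball of radius $\eta$. So $\widetilde\Theta(t)=\Theta(t_0)$ has exactly one solution in the larger ball, and it lies in the smaller one. This proves (i).

Taking $\widetilde\Theta=\Theta$, we see that distinct points of $Z$ in one fiber of $\Theta$ are more than $2\eta$ apart. Now take for $\widetilde\Theta$ the Taylor polynomial of degree $5N^2$, whose error is at most $2^{-5N^2}\le e^{-3N^2}$. The points of a fiber of $\Theta|_Z$ give distinct isolated points of a fiber of $\widetilde\Theta$. By Bézout's theorem there are at most $(5N^2)^N$ of them, and (ii) follows from the area formula. ∎

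We begin with the estimate from above.

**Proposition (3.2).** *Let $q=n-1$ if $Y=X$, and $q=n$ if $Y=\mathbb P^n\setminus X$. Fix $\epsilon>0$. The probability that $Y$ contains an $R$-disc centered in $B_x$ is at most $\exp(-(1-\epsilon)R^4/4q)$. Consequently*
$$\operatorname{Prob}\big(\sqrt d\,\rho(Y)>R\big)\le Cd^n\exp\Big(-(1-\epsilon)\frac{R^4}{4q}\Big).$$

*Proof:* The second assertion follows from the first by Brody's lemma, since $Cd^n$ balls $B_x$ cover $\mathbb P^n$.

Fix $\kappa<1$ and $b>\sqrt\pi$. By unitary invariance, it is enough to bound the probability that a map $f$ as in (2.3)(ii) exists in one given coordinate system. We may assume that the bounds of (2.1)(a) hold on $|w|\le(B+1)R$. Let $T$ and $u$ be as in (2.4).

Suppose first that $Y=X$. The set $\mathcal P$ contains an $e^{-R^3}$-net, for the supremum norm on $\overline\Delta$, with $e^{O(R^3)}$ elements. Approximate $f_1/R$ from this net, and $f_2,\dots,f_n$ by (2.4). We obtain a map $f^*$, taken from a list independent of $F$, with $|f-f^*|\le\sqrt nR^{-2}e^{-u}$ on $\overline\Delta$. We keep in the list only the maps bounded by $(B+1)R$ on $\overline\Delta$. Setting $y=0$, we have
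$$|\Phi^\sharp(f^*(\zeta))-y(\zeta)|\le R^Ce^{-u(\zeta)}\quad\text{on }\overline\Delta. \tag{1}$$

Now let $Y=\mathbb P^n\setminus X$, and choose $f^*$ in the same way. Write $\Phi\circ f=e^h$ with $|\operatorname{Im}h(0)|\le\pi$. On $\Delta_\sigma$ we have $\operatorname{Re}h\le B^2R^2$. By Harnack's inequality, either $\operatorname{Re}h\le-R^2$ on $\overline\Delta$, or $|h(0)|\le CR^2$. In the first case (1) holds with $y=0$.

In the second case, the Borel–Carathéodory inequality gives $|h|\le CR^2$ on $\Delta_{(1+\sigma)/2}$. Approximate $h$ by $h^*$ using (2.4), and put $y=\exp(h^*-|f^*|^2/2)$. This exponent differs by at most $e^{-u}$ from that of $\Phi^\sharp\circ f=\exp(h-|f|^2/2)$, and $|\Phi^\sharp\circ f|\le R^C$. So (1) holds again.

In all cases the pair $(f^*,y)$ belongs to a list, independent of $F$, of length at most $\exp(qT^2/4+CR^3)$. Fix one pair. For $z\in\mathbb C$ let
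$$U(z)=\max\{u(\zeta):\ \zeta\in\overline\Delta,\ f_1^*(\zeta)=z\},$$
with $U(z)=0$ if there is no such $\zeta$.

The image of $\Delta_s$ under a holomorphic function $\varphi$ has area at least $\pi s^2|\varphi'(0)|^2$, counted without multiplicity [ATU]. Apply this to the sets $\{U>t\}=f_1^*(\{u>t\})$. We get
$$\int_{\mathbb C}U\ \ge\ \kappa^2R^2\int_\Delta u\ =\ \pi\kappa^2R^2T/4 .$$
By averaging, the sum of $U$ over some translate of $b\mathbb Z[i]$ is at least $b^{-2}\int U$. For each point of this translate where $U>0$, choose $\zeta_j$ realizing the maximum.

Proposition (2.1)(b) applies to the points $f^*(\zeta_j)$. Hence (1) has probability at most
$$\prod_jR^Ce^{-2u(\zeta_j)}\le\exp\Big(-\frac{\pi\kappa^2}{b^2}\cdot\frac{R^2T}2+CR^2\log R\Big).$$
Summing over the list and substituting $T=R^2/q$, we obtain the bound
$$\exp\Big(-\Big(\frac{2\pi\kappa^2}{b^2}-1\Big)\frac{R^4}{4q}+CR^3\Big).$$
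It remains to take $\kappa$ close to $1$ and $b$ close to $\sqrt\pi$. ∎

We turn to the construction of large discs. For a polynomial $E=\sum E_\alpha w^\alpha$ put $\|E\|_R=\sum|E_\alpha|R^{|\alpha|}$. Call a polynomial $P$ *good* if, for every $E$ with $\|E\|_R\le e^{-R^5}$, there is a holomorphic map $g:\Delta\to\mathbb C^{n-1}$ with
$$|g|\le1,\qquad (P+E)(R\zeta,g(\zeta))\equiv0 .$$

**Proposition (3.3).** *Let $N=R^2$ be an integer, divisible by $n-2$ if $n\ge3$. Let $P$ be the sum of the terms of $\Phi$ of degree at most $R^5$. Then $P$ is good with probability at least $\exp(-\gamma N^2-CN\log N)$, where $\gamma=1/(4(n-2))$ for $n\ge3$ and $\gamma=56$ for $n=2$.*

*Proof:* Write $w=(R\zeta,y)$ and $\alpha=(l,\beta)$. Put $S=R^N/\sqrt{N!}$ and $\tau_l=R^l/(S\sqrt{l!})$, so that
$$P/S=\sum\xi_{l,\beta}\,\tau_l\,\zeta^ly^\beta/\sqrt{\beta!}.$$
We have $1\le S\le e^{N/2}$ and $S^{-1}=\tau_0\le\dots\le\tau_N=1$. Moreover $\tau_l\le1$ for all $l$, and $\tau_l\le2^{4N-l}$ for $l\ge4N$. Therefore
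$$\sum_l(1+l)\tau_l\le CN^2,\qquad\sum_{l>7N}(1+l)\tau_l\le CN8^{-N}. \tag{2}$$
Stirling's formula gives
$$\log\tau_l^2=-N\psi(l/N)+O(\log N)\qquad(0\le l\le N). \tag{3}$$
Let $W$ be the Banach algebra of power series in $\zeta$ with summable coefficients, with the $\ell^1$ norm.

Assume $n\ge3$. Set $m=n-2$, $J=N/m$, $\delta=R^{-5}$ and $y=(y_0,\dots,y_m)$. Write $\xi_{l;i}$ for the variable attached to $\zeta^ly_i$, and put $\xi_*=\xi_{N;m}$. We set aside the $N$ variables $\xi_{l,0}$ with $l<N$ and $\beta=0$. On the other coefficients of $P$ we impose the event $\mathcal E$ that

- $1\le|\xi_*|\le2$;
- $|\xi_{l,\beta}|\le\delta^2$ for the other indices with $|\beta|\le1$ and $l\le7N$;
- $|\xi_{l,\beta}|\le1+l+|\beta|$ for all remaining indices.

By independence, $\operatorname{Prob}(\mathcal E)\ge e^{-CN\log N}$. Decompose
$$P/S=\sum_{l<N}\xi_{l,0}\tau_l\zeta^l+\xi_*\zeta^Ny_m+Q(\zeta,y).$$
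On $\mathcal E$, (2) gives $\|Q(\zeta,g)\|_W\le CN^2\delta^2=o(\delta)$ whenever all $\|g_i\|_W\le2\delta$.

For $t=(t_{ij})\in\Delta^N$ put
$$g_i=\frac\delta J\sum_{0\le j<J}t_{ij}\zeta^j\qquad(0\le i<m).$$
Let $\Pi$ denote the projection onto the terms of degree at least $N$, and determine $g_m$ by
$$g_m=-\xi_*^{-1}\zeta^{-N}\,\Pi\,Q(\zeta,g). \tag{4}$$
By Cauchy's estimates the right side is a contraction of the ball $\|g_m\|_W\le\delta$, with constant at most $1/4$. So (4) has a unique solution there, holomorphic in $t$ and in the coefficients of $Q$.

For $l<N$, let $-\tau_l\Theta_l(t)$ be the coefficient of $\zeta^l$ in $Q(\zeta,g)$. Then $P$ vanishes on the graph of $g$ exactly when $(\xi_{l,0})_{l<N}=\Theta(t)$. Only terms with $\beta\ne0$ and $\zeta$-degree $l'\le l$ contribute to $\Theta_l$, and for these $\tau_{l'}\le\tau_l$. Hence $|\Theta_l|\le CN^2\delta^2\le1$, and Lemma (3.1) applies to $\Theta$.

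If $\|E\|_R\le e^{-R^5}$, the same construction works for $Q+E/S$. By the contraction estimate, each $\Theta_l$ changes by at most $Ce^{-R^5}/\tau_0\le e^{-3N^2}$. So by (3.1)(i), $P$ is good whenever $\mathcal E$ holds and $(\xi_{l,0})_{l<N}\in\Theta(Z)$. To estimate the volume of $\Theta(Z)$ we need the

*Claim (3.4). For every $t\in\overline\Delta{}_{1/4}^{\,N}$,*
$$\mathbb E\big(|\det\Theta'(t)|^2\ \big|\ \mathcal E\big)\ge\exp\Big(-\frac{N^2}{4m}-CN\log N\Big)$$
*after averaging over the rotations $t_{ij}\mapsto e^{\sqrt{-1}\,\theta_{ij}}t_{ij}$.*

*Proof of Claim (3.4):* Fix $\xi_*$. Then $\det\Theta'$ is a bounded holomorphic function of $t$ and of the coefficients of $Q$. Their joint distribution is invariant under separate rotations, so distinct monomials are orthogonal. It is therefore enough to find one large term in the Taylor expansion.

Set to zero all coefficients of $Q$ except the $\xi_{l;i}$ with $l\le N$, and put $A_i=\sum_{l\le N}\xi_{l;i}\tau_l\zeta^l$. Equation (4) is now linear, and $-\sum\tau_l\Theta_l\zeta^l$ is the remainder of $\sum_{i<m}A_ig_i$ on division by $A_m$. As $A_m$ has leading coefficient $\xi_*$,
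$$\det\Theta'=\pm(\delta/J)^N\,\xi_*^{-J}\,D\prod_{l<N}\tau_l^{-1}.$$
Here $D$ is the determinant of the map $(g_0,\dots,g_m)\mapsto\sum A_ig_i$, from $(m+1)$-tuples of polynomials of degree less than $J$ to polynomials of degree less than $(m+1)J$.

The entry in row $k$ and column $(i,j)$ is $\xi_{k-j;i}\tau_{k-j}$ if $0\le k-j\le N$, and zero otherwise. The assignment $k(i,j)=(m+1)j+i$ contributes to $D$ the term
$$\pm\prod_{i=0}^m\prod_{j=0}^{J-1}\xi_{mj+i;i}\,\tau_{mj+i}.$$

No other assignment gives this monomial. Indeed the monomial determines $\sum(k(i,j)-j)^2$. By the rearrangement inequality, this sum is minimal exactly when $k(i,j)-j\in[mj,mj+m]$ for all $i,j$, which is the case for our assignment. Then for each $i$ the sequence $k(i,j)-j$ is nondecreasing in $j$, so it is determined by the monomial.

Apart from $\xi_*$, the monomial is a product of $O(N)$ distinct variables, each of conditional second moment at least $c\delta^4$. Finally, by (3),
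$$\prod_{i,j}\tau_{mj+i}^2\prod_{l<N}\tau_l^{-2}=\exp\Big(-\frac{m+1}m\cdot\frac{N^2}4+\frac{N^2}4+O(N\log N)\Big).$$
This proves Claim (3.4).

Integrate the claim over $t$. Outside $Z$ the integrand is at most $e^{-2N^2}$, which is negligible. So (3.1)(ii) gives
$$\mathbb E\big(\operatorname{vol}\Theta(Z)\ \big|\ \mathcal E\big)\ge\exp\Big(-\frac{N^2}{4m}-CN\log N\Big).$$
The vector $(\xi_{l,0})_{l<N}$ is independent of $\mathcal E$ and $\Theta$, and it has density at least $C^{-N}$ on $\overline\Delta{}^N$. The case $n\ge3$ follows.

For $n=2$ take $\delta=e^{-N}$ and write $P+E=\xi_{0,1}y+Q(\zeta,y)$. Require $|\xi_{0,1}|\ge1$. Require $|\xi_{l,\beta}|\le\delta^2$ for the other $14N+1$ indices with $\beta\le1$ and $l\le7N$, and $|\xi_{l,\beta}|\le1+l+\beta$ for the rest. This has probability at least $e^{-56N^2-CN}$. For $\|g\|_W\le2\delta$, (2) gives
$$\|Q(\zeta,g)\|_W\le CS(N^2\delta^2+N8^{-N})+e^{-R^5}\le\delta/4.$$
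Hence $g=-\xi_{0,1}^{-1}Q(\zeta,g)$ has a solution by contraction, and $P$ is good. ∎

The terms of $\Phi$ omitted from $P$ are controlled by the estimate
$$\sum_{|\alpha|>R^5}|\alpha|\frac{R^{|\alpha|}}{\sqrt{\alpha!}}\le\sum_{k>R^5}k\frac{(nR)^k}{\sqrt{k!}}\le e^{-2R^5}. \tag{5}$$
Suppose that $P$ is good and $\|\Phi-P\|_R\le e^{-R^5}/2$. Taking $E=\Phi-P$, we find a disc $(R\zeta,g(\zeta))$ in $X$. Taking $E=\Phi-P-e^{-R^5}/2$, we find one on which $\Phi$ is a nonzero constant, hence a disc in the complement. Both have center in $|w|\le1$. Thus for both choices of $Y$,
$$\sqrt d\,\rho_x(Y)\ge R/(1+1/d). \tag{6}$$

*Proof of Theorems (1.2) and (1.3):* The upper bounds follow from Proposition (3.2), on taking $R^4/\log d$ equal to any constant greater than $4nq$.

For the lower bounds fix $0<\eta<1/4$, and choose $N=R^2$ as in (3.3) with
$$\gamma R^4=(1-4\eta+o(1))\,n\log d .$$
Choose points $x_1,\dots,x_M$ at mutual distance at least $d^{-1/2+\eta}$, with $M\ge cd^{n-2n\eta}$, and unitary coordinates at each of them. Let $\Phi_i$ and $P_i$ be the corresponding polynomials. Each $P_i$ is good with probability at least $d^{-n+4n\eta-o(1)}$. If the $P_i$ were independent, one of them would be good with probability tending to $1$.

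They are close enough to being independent. Up to constant factors, the coefficients of $P_i$ are the scalar products of $F$ with the orthonormal monomials $e_{i,\alpha}$, $|\alpha|\le R^5$, of the $i$-th coordinate system. The scalar product is $\binom{d+n}n$ times the $L^2$ product for the probability measure on the unit sphere.

At distance $\theta$ from $x_i$ we have $|e_{i,\alpha}|\le d^{R^5/2}(\cos\theta)^{d-R^5}$. For $i\ne j$, every point is at distance at least $d^{-1/2+\eta}/2$ from $x_i$ or from $x_j$. Hence $|\langle e_{i,\alpha},e_{j,\beta}\rangle|\le\exp(-d^\eta)$ for large $d$. The Gaussian vector of all the $\langle F,e_{i,\alpha}\rangle$ has dimension $d^{O(1)}$, so its covariance matrix tends to the identity in Hilbert–Schmidt norm. Its total variation distance from a standard Gaussian vector therefore tends to $0$. So some $P_i$ is good with probability tending to $1$.

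By Markov's inequality, $\sum|a_I|^2\le d^{2n}$ with probability tending to $1$. Then all coefficients, in all unitary coordinate systems, are bounded by $d^n$. By (5),
$$\|\Phi_i-P_i\|_R\le d^ne^{-2R^5}\le e^{-R^5}/2\quad\text{for all }i.$$
So (6) holds at some $x_i$. Letting $\eta\to0$ we obtain the constant $(n/\gamma)^{1/4}$. It equals $(4n(n-2))^{1/4}$ for $n\ge3$, and it exceeds $2/5$ for $n=2$. ∎

**(3.5)** *Remark.* We do not determine the exact constant, nor do we prove that $\sqrt d\,\rho(X)/(\log d)^{1/4}$ converges. The numbers $n-1$ and $n-2$ in Theorem (1.2) are the ranks of the normal bundles of an immersed disc in $\mathbb P^n$ and in $X$. They enter as the number of functions counted in (3.2) and the number of free functions in (3.3).

*Proof of Theorem (1.4):* For the lower bound, apply (3.3) with an admissible $R'\in[2R,3R]$ in place of $R$. Require also that $|\xi_\alpha|\le|\alpha|$ for $|\alpha|>R'^5$. This is an independent event of probability at least $1/2$. The assertion follows from (5) and (6).

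For the upper bound suppose that $\sqrt d\,\rho_x(Y)>R$. After rescaling there is a disc $f$ in $Y$, centered in $B_x$, such that $\lambda(\zeta)=\sqrt d\,\|f'(\zeta)\|$ satisfies $\lambda(0)=R$. Put
$$s_k=2^{-k/2}/8,\qquad R_k=2^{k/2}R/8,\qquad\zeta_0=0.$$
Given $\zeta_k$ with $\lambda(\zeta_k)=2^kR$, stop if $\lambda\le2^{k+1}R$ on $|\zeta-\zeta_k|\le s_k$. Otherwise let $\zeta_{k+1}$ be a point nearest to $\zeta_k$ with $\lambda=2^{k+1}R$. The process stops, because $\sum s_k<1/2$ and $\lambda$ is bounded on $\Delta_{1/2}$.

The image of the segment $[\zeta_j,\zeta_{j+1}]$ has length at most $2R_j/\sqrt d$. So at the last step, $f(\zeta_k+s_k\zeta)$ is an $R_k$-disc centered within $CR_k/\sqrt d$ of $x$.

If $R_k\le d^{1/11}$, cover this region by $CR_k^{2n}$ balls of radius $1/\sqrt d$ and use the first assertion of (3.2). Otherwise $\sqrt d\,\rho(Y)>d^{1/11}$, and we use the second. The total probability is at most
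$$\sum_{k\ge0}CR_k^{2n}e^{-cR_k^4}+Cd^ne^{-cd^{4/11}}.$$
After decreasing $c$, this is at most $e^{-cR^4}$ for $R_0\le R\le d^{1/12}$. ∎

**(3.6)** *Remark.* The proofs use no known case of Kobayashi's conjecture. On the other hand they require $d$ to be large in terms of $n$, and they do not improve the degree bounds of [BK] and [GHX].

**(3.7)** *Remark.* Since $\rho$ is monotone under inclusion, the upper bounds hold simultaneously for $V\cap X$ and $V\setminus X$, for all subvarieties $V\subset\mathbb P^n$.
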